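# Smooth numbers have exponent of distribution 2/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $y$-smooth numbers up to $x$, for $(\log x)^C\le y\le x^{1/C}$, are equidistributed in a fixed residue class on average over moduli up to $x^{2/3-\varepsilon}$. The best previous exponent was $5/8$, due to Pascadi. The proof uses no automorphic forms. It treats a determinant equation by the circle method, Weil's bound, and a count of long walks in a graph.

## 1. Introduction

An integer is *$y$-smooth* if all its prime factors are at most $y$. Let $\Psi(x,y)$ count the $y$-smooth $n\le x$. Let $\Psi_q(x,y)$ count those coprime to $q$, and $\Psi(x,y;a,q)$ those congruent to $a$ modulo $q$. Smooth numbers have *exponent of distribution* $\alpha$ if, for all $a\ne0$ and $A,\varepsilon>0$, there is a $C$ such that
$$
\sum_{\substack{q\le x^{\alpha-\varepsilon}\\(q,a)=1}}\Big|\Psi(x,y;a,q)-\frac{\Psi_q(x,y)}{\varphi(q)}\Big|\ll\frac{\Psi(x,y)}{(\log x)^A}
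\qquad\big((\log x)^C\le y\le x^{1/C}\big).\tag{1.1}
$$

Results with $\alpha=1/2$ were proved by Granville [G] and Harper [H], among others. Fouvry and Tenenbaum [FT] reached $3/5$, with $x$ in place of $\Psi(x,y)$ on the right, using work of Bombieri, Friedlander and Iwaniec [BFI]. Drappeau [D] proved (1.1) with $\alpha=3/5$. Pascadi [P1] obtained $66/107$, and $5/8$ under Selberg's eigenvalue conjecture. He then made $5/8$ unconditional [P2], and to our knowledge this is the current record. For residues as large as $x$, which we do not treat, Yang [Y] and Jain [Ja] recently obtained $153/256$.

We prove the exponent $2/3$, which is described in [P1] as the natural barrier for the dispersion method in this problem.

**Theorem 1.** *Let $\varepsilon>0$. There are $C,\delta>0$ such that the following holds. Let $x\ge 3$, $(\log x)^C\le y\le x^{1/C}$, $u=\log x/\log y$, and let $a_1,a_2$ be integers with $1\le|a_1|,|a_2|\le x^\delta$. Then for every $A>0$,*
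$$
\sum_{\substack{q\le x^{2/3-\varepsilon}\\(q,a_1a_2)=1}}\Big|\Psi(x,y;a_1\overline{a_2},q)-\frac{\Psi_q(x,y)}{\varphi(q)}\Big|
\ll_{\varepsilon,A}\Psi(x,y)\Big(\frac{e^{-\delta u/\log^2(u+1)}}{(\log x)^A}+y^{-\delta}\Big).\tag{1.2}
$$
*In particular, (1.1) holds with $\alpha=2/3$.*

Theorem 1 follows from a power-saving bound for the characters of large conductor. As in [D], put
$$
\mathcal E_D(n;q)=1_{n\equiv1\ (q)}-\frac1{\varphi(q)}\sum_{\substack{\chi\bmod q\\ \operatorname{cond}\chi\le D}}\chi(n).
$$

**Theorem 2.** *Let $\varepsilon>0$, let $\eta>0$ be sufficiently small in terms of $\varepsilon$, and put $D=x^\eta$. Suppose $1\le y,|a_1|,|a_2|\le x^{\eta/10}$. If $f$ is completely multiplicative, $1$-bounded and supported on $y$-smooth numbers, then*
$$
\sum_{\substack{q\le x^{2/3-\varepsilon}\\(q,a_1a_2)=1}}\Big|\sum_{n\le x}f(n)\,\mathcal E_D(n\overline{a_1}a_2;q)\Big|\ll_{\varepsilon,\eta}x^{1-\eta/10}.
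$$

### Method

We apply Cauchy–Schwarz twice, as in [BFI, D, P1]. For moduli of size $Q$ this leads to the equation
$$\ell_1n_1n_2-\ell_2n_3n_4=h.$$
Here $h$ is small, the $n_i\approx x/Q$ have smooth weights, and the $\ell_i\approx L=Q^2/x$ have arbitrary weights. Spectral theory handles $L<x^{1/4}$, which gives $5/8$. Our main new estimate, Proposition 5, handles $L<x^{1/3}$.

We detect the equation by the circle method with denominators $ps$, where $p\approx x^\varepsilon$ is a fixed prime. After Poisson summation, each of the two exponential sums depends only on an element of $\mathbb F_p$ and on one of about $L^3$ further parameters. We regard these parameters as the vertices of a bipartite graph with about $x/p$ edges. Each edge carries a phase modulo $p$. If $L<x^{1/3-\varepsilon}$, the degree is a power of $x$, so many long walks share their endpoints. Weil's bound shows that the phases of these walks cancel.

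Covering the circle by arcs with chosen denominators is due to Jutila [Ju]. The auxiliary prime is modelled on Munshi's conductor-lowering device [Mu]. Lemma 2 is in the spirit of the restriction estimates of Mockenhaupt and Tao [MT].

### Notation and quoted results

We write $e(z)=e^{2\pi iz}$, $e_q(z)=e(z/q)$, and $n\sim N$ for $N<n\le2N$. The symbol $\mathbb E$ denotes an average, and $P^+(n)$, $P^-(n)$ are the largest and smallest prime factors of $n$. A bar on a residue denotes its inverse. We assume $\varepsilon<1/10$, and that the main parameter ($x$, $X$ or $K$) is large. A quantity is *negligible* if it is smaller than every fixed negative power of that parameter.

Put $\mathrm{Kl}(m,n;q)=\sum_{z\in(\mathbb Z/q)^\times}e_q(mz+n\bar z)$. Besides the large sieve [IK, Theorem 7.13], we use the following known facts.

**(A) Weil's bounds** (see [B]). For a prime $p$ we have $|\mathrm{Kl}(1,m;p)|\le2\sqrt p$. If $n\ge1$, $a_j\in\mathbb F_p^\times$, and $b_1,\dots,b_n\in\mathbb F_p$ are distinct, then
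$$\sum_{t\notin\{-b_j\}}e_p\Big(\sum_{j\le n} \frac{a_j}{t+b_j}\Big)\ll_n\sqrt p.$$

**(B) Ramanujan's bound and Selberg's identity.** We have $|\mathrm{Kl}(m,0;q)|\le(m,q)$ and
$$\mathrm{Kl}(m,n;q)=\sum_{f\mid(m,n,q)}f\,\mathrm{Kl}(1,mn/f^2;q/f).$$

**(C) Separation of variables** [IK, Lemma 13.11]. There is a function $\xi$ with $\int|\xi|\ll\log x$ such that $1_{n\le x}=\int\xi(t)n^{it}dt$ for all integers $n\ge1$.

**(D) Small conductors** ([D, Lemme 5], following [H]). There are $\eta_1,\delta,C>0$ such that, for $(\log x)^C\le y\le x$, the sum
$$\sum_{q\le x}\frac1{\varphi(q)}\sum_{\substack{\chi\bmod q\\1<\operatorname{cond}\chi\le x^{\eta_1}}}\Big|\sum_{n\le x,\ P^+(n)\le y}\chi(n)\Big|$$
is bounded by the right side of (1.2).

**(E) Factorization.** Every integer $k>L_0\ge1$ is uniquely $k=\ell n$ with $L_0<\ell\le L_0P^-(\ell)$ and $P^+(n)\le P^-(\ell)$. To see this, multiply the prime factors of $k$ in decreasing order until the product exceeds $L_0$.

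## 2. Four lemmas

**Lemma 1.** *Let $p$ be prime and $k\ge1$ an integer. Take a finite bipartite multigraph with vertex classes $\mathcal V,\mathcal W$, where $|\mathcal V|\le p^{2k-1}$. Each edge $\mathfrak e$ has endpoints $v_{\mathfrak e},w_{\mathfrak e}$, a weight $|\phi_{\mathfrak e}|\le1$, a coefficient $a_{\mathfrak e}\in\mathbb F_p^\times$ and a label $b_{\mathfrak e}\in\mathbb F_p$. Suppose that every vertex meets at most $\Gamma/p$ edges with any given label. For $t\in\mathbb F_p$ put $\psi_{\mathfrak e}(t)=e_p(a_{\mathfrak e}/(t+b_{\mathfrak e}))$, with $\psi_{\mathfrak e}(-b_{\mathfrak e})=0$. Then for all functions $F,G$,*
$$
\mathbb E_t\sum_{\mathfrak e}\phi_{\mathfrak e}\psi_{\mathfrak e}(t)F(v_{\mathfrak e},t)G(w_{\mathfrak e},t)
\ll_k\frac{\Gamma}{p^{1/(8k)}}\Big(\sum_v\big(\mathbb E_t|F(v,t)|^4\big)^{1/2}\Big)^{1/2}\Big(\sum_w\mathbb E_t|G(w,t)|^2\Big)^{1/2}.
$$

*Proof.* Let $T_t$ be the matrix whose $(v,w)$ entry is the sum of $\phi_{\mathfrak e}\psi_{\mathfrak e}(t)$ over the edges joining $v$ to $w$. Put $T=\bigoplus_tT_t$, and use the norm $\|G\|^2=\sum_w\mathbb E_t|G|^2$, and similarly for $F$. By Cauchy–Schwarz, and Hölder's inequality in the spectral decomposition of $TT^*$, the left side is at most
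$$\|G\|\,\|F\|^{1-1/k}\langle(TT^*)^k\bar F,\bar F\rangle^{1/(2k)}.$$
Put $f(v)=(\mathbb E_t|F(v,t)|^4)^{1/4}$ and $\kappa(v,v')=(\mathbb E_t|(T_tT_t^*)^k(v,v')|^2)^{1/2}$. Then $\|F\|\le\|f\|_2$. Since $\kappa$ is symmetric,
$$\langle(TT^*)^k\bar F,\bar F\rangle\le\sum_{v,v'}f(v)f(v')\kappa(v,v')\le\|f\|_2^2\max_v\sum_{v'}\kappa(v,v').$$
It therefore suffices to show that $\sum_{v'}\kappa(v,v')\ll_k\Gamma^{2k}p^{-1/4}$ for each $v$.

The entry $(T_tT_t^*)^k(v,v')$ is a sum over the walks $\mathfrak e_1,\dots,\mathfrak e_{2k}$ from $v$ to $v'$. Each walk contributes a $1$-bounded constant times
$$e_p\Big(\sum_j(-1)^{j-1}\frac{a_{\mathfrak e_j}}{t+b_{\mathfrak e_j}}\Big),$$
read as zero when a denominator vanishes. At most $\Gamma^{2k}$ walks start at $v$. Of these, $O_k(\Gamma^{2k}/p)$ repeat a label, and we bound their contribution trivially.

Let $N(v')$ count the remaining walks from $v$ to $v'$. At most $(2k)!(\Gamma/p)^{2k}$ of them have any given set of labels. If two of them have different sets of labels, the difference of their rational functions has a pole. By (A), their inner product in $t$ is then $O_k(p^{-1/2})$. So the mean square of the sum over these walks is
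$$\ll_k p^{-1/2}N(v')^2+(\Gamma/p)^{2k}N(v').$$
Take square roots, sum over $v'$, and use $\sum_{v'} N(v')\le\Gamma^{2k}$. This gives
$$\sum_{v'}\kappa(v,v')\ll_k\Gamma^{2k}\big(p^{-1}+p^{-1/4}+p^{-k}|\mathcal V|^{1/2}\big)\ll\Gamma^{2k}p^{-1/4}.\qquad\square$$

**Lemma 2.** *For odd squarefree $q$ and any complex numbers $\alpha_m$,*
$$
\sum_{\mu\in(\mathbb Z/q)^\times}\ \sum_{\xi\bmod q}\Big|\sum_{m\bmod q}\alpha_m\mathrm{Kl}(1,\mu m;q)e_q(\xi m)\Big|^4\le\tau(q)^5q^4\|\alpha\|_2^4 .
$$

*Proof.* After permuting the pairs $(\mu,\xi)$, the linear map in question is the tensor product of the maps for the primes dividing $q$. By Minkowski's inequality, the $\ell^2\to\ell^4$ norm of a tensor product is at most the product of the norms. So we may assume that $q=p$ is prime.

Write $\mathcal K(z)=\mathrm{Kl}(1,z;p)$, which is real. Summing over $\xi$, the left side becomes $p\sum_{n\bmod p}\Sigma_n$, where
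$$\Sigma_n=\sum_{\mu\ne0}\Big|\sum_m\beta_m\mathcal K(\mu m)\mathcal K(\mu(m+n))\Big|^2,\qquad\beta_m=\alpha_m\overline{\alpha_{m+n}}.$$
By (A), $\Sigma_0\le16p^3\|\alpha\|_2^4$.

Let $n\ne0$. Open both Kloosterman sums, and let $t$ be the ratio of the two variables of summation. This gives
$$\mathcal K(\mu m)\mathcal K(\mu(m+n))=\sum_{t\ne0}\mathcal K\big(\mu(1+\bar t)(m+(m+n)t)\big).$$
The argument on the right equals $\mu z$ exactly when $(m+n)t^2+(2m+n-z)t+m=0$. With $\chi$ the Legendre symbol, this equation has
$$1+\chi\big((z-n)^2-4mz\big)-1_{m=0}-1_{m=-n}$$
solutions $t\neq0$. Since $\sum_z\mathcal K(\mu z)=0$, it follows that
$$\Sigma_n=\sum_{\mu\ne0}\Big|\sum_z\mathcal K(\mu z)\nu(z)\Big|^2,\qquad\nu(z)=\sum_m\beta_m\chi\big((z-n)^2-4mz\big).$$

The map $z\mapsto(z-n)^2/(4z)$ is at most two-to-one, and convolution with $\chi$ has norm $\sqrt p$. Hence $\sum_{z\ne0}|\nu(z)|^2\le2p\|\beta\|_2^2$. Also $|\nu(0)|^2\le p\|\beta\|_2^2$ and $\mathcal K(0)=-1$. Finally,
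$$\sum_{\mu\bmod p}\mathcal K(\mu z)\mathcal K(\mu z')=p^21_{z=z'}-p\qquad(zz'\ne0).$$
Together these give $\Sigma_n\le6p^3\|\beta\|_2^2$. Summing over $n$, the left side is at most $22p^4\|\alpha\|_2^4$. $\square$

For the next lemma and for Section 3, let $Z$ be a small fixed positive power of $X$. We write $f\lesssim g$ for $f\ll Z^{O(1)}g$, where the exponent $O(1)$ is absolute. This notation absorbs factors $X^{o(1)}$.

Call $W:\mathbb R^2\to\mathbb C$ *tame* if, for all $\mathbf j$ and $n\ge0$,
$$\partial^{\mathbf j}W(\mathbf x)\ll_{\mathbf j,n}Z^{O(1+|\mathbf j|+n)}(1+|\mathbf x|)^{-n}.$$
A tame function is negligible outside a ball of radius $\lesssim1$. Tameness is preserved by full and partial Fourier transforms, by multiplication by $e(\nu x_1x_2)$ with $\nu\lesssim1$, and by dilation by $\sigma$ with $\sigma^{\pm1}\lesssim1$.

Call $W$ *null* if
$$\iint W(\mathbf x)e(\nu x_1x_2)\,d\mathbf x=0\qquad\text{for all }\nu\in\mathbb R.$$
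This property is preserved by multiplication by $e(\nu x_1x_2)$ and by dilation of either variable. For any $W$, the function
$$W(x_1,x_2)-W(x_1/2,2x_2)\tag{2.1}$$
is null.

Let $\widetilde W$ be the Fourier transform of $W$ in the second variable. Then
$$\iint W e(\nu x_1x_2)\,d\mathbf x=\int\widetilde W(z,-\nu z)\,dz,\qquad\iint\widehat W e(\nu x_1x_2)\,d\mathbf x=\int\widetilde W(\nu z,z)\,dz.$$
So $W$ is null exactly when $\widetilde W$ has integral zero on every line through the origin (the vertical line follows by continuity). In that case $\widehat W$ is null too.

**Lemma 3.** *Let $W$ be tame and null. Let $\omega:\mathbb Z^2\to\mathbb C$ be $1$-bounded, with period $B\lesssim1$ in each variable. For $0<A_1,A_2\le X^{O(1)}$ and all real $\theta$,*
$$\sum_{n_1,n_2\in\mathbb Z}W\Big(\frac{n_1}{A_1},\frac{n_2}{A_2}\Big)\omega(n_1,n_2)e(\theta n_1n_2)\lesssim1+A_1+A_2.$$

*Proof.* By symmetry and the trivial bound, we may assume $1\le A_1\le A_2$. Poisson summation in $n_2$ turns the sum into
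$$A_2\sum_{n_1,j\in\mathbb Z}\widetilde\omega(n_1,j)\,\widetilde W\Big(\frac{n_1}{A_1},A_2\Big(\frac jB-\theta n_1\Big)\Big),$$
where $\widetilde\omega$ is $1$-bounded with period $B$. The arguments of $\widetilde W$ form a lattice of covolume $A_2/(BA_1)\ge1/B$. Let $\mathbf v$ be a shortest nonzero vector of this lattice, so that $|\mathbf v|\ge X^{-O(1)}$. Let $R$ be a sufficiently large absolute power of $Z$.

If $|\mathbf v|\ge1/(BR)$, the lattice sum is trivially $\lesssim1$. Otherwise the lattice points off the line $\mathbb R\mathbf v$ have norm at least $R$, and their contribution is negligible. On the line, $\widetilde\omega$ is constant on cosets of $B\mathbb Z\mathbf v$, and these cosets have spacing less than $1/R$. By Poisson summation, the sum over each coset is a multiple of the integral of $\widetilde W$ on the line, plus a negligible error. That integral is zero. $\square$

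**Lemma 4** (after Jutila). *Let $S$ be large and $(\log S)^2\le Y\le S/5$. For all $\vartheta\in\mathbb R/\mathbb Z$ outside a set of measure $O((\log S)^4/Y)$, there are at least five primes $s\sim S$ such that $\vartheta$ is within $Y/S^2$ of a reduced fraction $\alpha_0/s$.*

*Proof.* Let $N(\vartheta)$ count such fractions. Each $s$ contributes at most one. The mean of $N$ is $\asymp Y/\log S$. Evaluating the Ramanujan sums, its $n$th Fourier coefficient for $n\ne0$ is
$$\ll\min(Y/S^2,1/|n|)\,S\log(2|n|).$$
So its variance is $\ll Y(\log S)^2$, and Chebyshev's inequality gives the result. $\square$

## 3. The determinant equation

**Proposition 5.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $Z=X^\delta$, $1\le L\le X^{1/3-\varepsilon}$ and $U=X/L$. Let $h,B$ be integers with $1\le|h|,B\le Z$. Let each of $\lambda_1,\lambda_2$ have the form*
$$\lambda(u)=\sum_{n_1n_2=u}W\Big(\frac{n_1}{A_1},\frac{n_2}{A_2}\Big)\omega(n_1,n_2),$$
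*where the data, which may differ for the two sequences, satisfy:*

- *$A_1A_2=U$ and $A_1,A_2\le ZX^{1/2}$;*
- *$W$ is supported in $[1/Z,Z]^2$ and $\partial^{\mathbf j}W\ll_{\mathbf j}Z^{|\mathbf j|}$;*
- *$\omega$ is $1$-bounded with period $B$ in each variable.*

*If one of the two weights $W$ is null, then*
$$\sum_{\ell_1,\ell_2\le L}\Big|\sum_{\ell_1u_1-\ell_2u_2=h}\lambda_1(u_1)\lambda_2(u_2)\Big|\ll X^{1-\delta}.$$

By symmetry, we assume that the weight of $\lambda_1$ is null. We will often use the following trivial bound: by the divisor bound, the terms with $\ell_iu_i$ in a set $\mathcal N$ contribute $\ll X^{o(1)}|\mathcal N|$.

### Step 1. Reduction to squarefree coefficients

Suppose the proposition holds with exponent $\delta_0$ for the sum restricted to squarefree $\ell_i$ coprime to $2hB$. We deduce it in general with $\delta=\delta_0/100$.

Write $\ell_i=g_iq_i$, where $q_i$ is the product of the primes that divide $\ell_i$ exactly once and do not divide $2hB$. Put $R=X^{\delta_0/4}$. Summing over the possible values of $g_i$, we have $\sum g_i^{-2/3}\ll X^{o(1)}$. So the terms with some $g_i>R$ contribute $\ll Z^3XR^{-1/3}$.

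Now fix $g_1,g_2\le R$. If the equation has a solution then $(\ell_1,\ell_2)\mid h$, so $q_1q_2$ is coprime to $2hBg_1g_2$. The sequence $\lambda_i(u/g_i)$ has the required form, with weight $W(x_1/g_i,x_2)$ and period $Bg_1g_2$. Hence these terms contribute $\ll R^2X^{1-\delta_0}$ in total. Both bounds are $\ll X^{1-\delta}$.

It remains to treat the restricted sum, with $\delta$ to be chosen at the end. Fix a prime $p\sim X^\varepsilon$, and put
$$J=X/L^2,\qquad S=(J/p)^{1/2},\qquad k=\lceil1/\varepsilon\rceil .$$
Since $L\le X^{1/3-\varepsilon}$, for small $\delta$ we have
$$S^2\ge pL,\qquad S\ge X^{1/6}>p>Z.\tag{3.1}$$

We now write $q_i$ for $\ell_i$. The terms with some $q_i\le L/Z^4$ contribute $\ll X/Z$, and those with $p\mid q_1q_2$ contribute $\lesssim X/p$. So we may restrict to the set $\mathcal Q$ of pairs with $L/Z^4<q_i\le L$ for which $q_1q_2$ is squarefree and coprime to $2hBp$. For such a pair, the inner sum equals $\int_0^1I(\theta)\,d\theta$, where
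$$I(\theta)=\sum_{q_1u_1\equiv h\ (q_2)}\ \sum_{q_2u_2\equiv-h\ (q_1)}\lambda_1(u_1)\lambda_2(u_2)\,e\Big(\theta\,\frac{q_1u_1-q_2u_2-h}{q_1q_2}\Big).$$
The fraction here is an integer.

### Step 2. Sets of small measure

For any measurable $\mathcal B\subset[0,1]$ that does not depend on $(q_1,q_2)$, we claim that
$$\sum_{\mathcal Q}\int_{\mathcal B}|I(\theta)|\,d\theta\lesssim X|\mathcal B|^{1/4}.\tag{3.2}$$

For a sequence $\lambda$ supported on $|u|\le X^{O(1)}$, put $\rho(n)=\sum_u\lambda(u+n)\overline{\lambda(u)}$ and $\widehat\lambda(\theta)=\sum_u\lambda(u)e(u\theta)$. The divisor bound and the identity $\sum_n|\rho(n)|^2=\int_0^1|\widehat\lambda|^4$ give
$$\sum_{r\le L}\sum_{j\in\mathbb Z}|\rho(jr)|^2\lesssim L\|\lambda\|_2^4+\|\lambda\|_2^2\,\|\widehat\lambda\|_\infty^2.\tag{3.3}$$

We have $\|\lambda_1\|_2^2\lesssim U$, and Lemma 3 gives $\|\widehat\lambda_1\|_\infty^2\lesssim X=UL$. By (3.3), the functions
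$$P_q(\theta)=\sum_{n\bmod q}\Big|\sum_{u\equiv n\ (q)}\lambda_1(u)e(\theta u/q)\Big|^2=\sum_j\rho(jq)e(j\theta)$$
satisfy $\sum_{q\le L}\int_0^1P_q^2\lesssim LU^2$. By Cauchy–Schwarz, $\sum_{q\le L}\int_{\mathcal B}P_q\lesssim X|\mathcal B|^{1/2}$.

Now $|I|=|I_1||I_2|$, where $I_i$ is the sum over $u_i$. For fixed $q_2$, each class $h\overline{q_1}\bmod q_2$ arises from $\lesssim1$ values of $q_1$. So $\sum_{\mathcal Q}\int_{\mathcal B}|I_1|^2\lesssim X|\mathcal B|^{1/2}$. By Parseval, $\sum_{\mathcal Q}\int_0^1|I_2|^2\lesssim L^2J=X$. Cauchy–Schwarz now gives (3.2).

### Step 3. Dissection of the circle

Let $Y\le p^{1/2}$ be a fixed positive power of $X$, to be chosen later. Let $\mathcal B_1$ be the set of $\theta$ for which $p\theta$ is exceptional in Lemma 4. Let $\mathcal B_2$ be the set of $\theta$ within $Y/J$ of a fraction with denominator at most $2S$. Then $|\mathcal B_1|\lesssim1/Y$ and $|\mathcal B_2|\ll Y/p\le1/Y$.

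Take $(q_1,q_2)\in\mathcal Q$ and a non-exceptional $\vartheta$. By (3.1), at most four primes $s\sim S$ divide $q_1q_2$. Choose the least prime $s\nmid q_1q_2$ supplied by Lemma 4, and write
$$\vartheta=\alpha_0/s+p\beta,\qquad|\beta|\le Y/J.$$

The solutions of $p\theta=\vartheta$ in $\mathbb R/\mathbb Z$ are $\theta=\alpha/(ps)+\beta$ with $\alpha\equiv\alpha_0\pmod s$. The one with $p\mid\alpha$ lies in $\mathcal B_2$. The others are given by
$$\bar\alpha\equiv d+st\pmod{ps},\qquad t\in\mathbb F_p,\quad t\ne-d\bar s,$$
where $0<d<s$ and $d\equiv\overline{\alpha_0}\pmod s$. The choice of $(s,d,\beta)$ does not involve $t$.

Call $\mathfrak e=(q_1,q_2,s,d)$ an *edge* if $(q_1,q_2)\in\mathcal Q$, $s\sim S$ is a prime not dividing $q_1q_2$, and $0<d<s$. Integrating over $\beta$ and using (3.2), we obtain
$$\sum_{\mathcal Q}\Big|\int_0^1I\Big|\lesssim XY^{-1/4}+Y\sup_{\beta,\phi}|\mathcal T|,\tag{3.4}$$
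where
$$\mathcal T=\frac pJ\,\mathbb E_t\sum_{\mathfrak e:\ p\,\nmid\, d+st}\phi_{\mathfrak e}\,I\Big(\frac{\overline{d+st}}{ps}+\beta\Big).$$
The supremum is over $|\beta|\le Y/J$ and over weights $|\phi_{\mathfrak e}|\le1$ that do not depend on $t$.

In Steps 4 to 6, the symbol $\lesssim$ and the word "tame" refer to $YZ$ in place of $Z$.

### Step 4. Poisson summation

Put $c=ps$ and $\alpha=\overline{d+st}$. Since $(c,q_1q_2)=1$,
$$I(\alpha/c+\beta)=e\Big(-\frac{\beta h}{q_1q_2}\Big)\,e_c(-\alpha h\overline{q_1q_2})\,V_1\overline{V_2},$$
where
$$V_1=\sum_{q_1u\equiv h\ (q_2)}\lambda_1(u)e(\beta u/q_2)e_c(\alpha\overline{q_2}u),$$
and $V_2$ is the same sum with $(\lambda_1,q_1,q_2,h)$ replaced by $(\overline{\lambda_2},q_2,q_1,-h)$. Moreover
$$e_c(-\alpha h\overline{q_1q_2})=e_s(-h\overline{dpq_1q_2})\,e_p\Big(\frac{a_{\mathfrak e}}{t+b_{\mathfrak e}}\Big),\qquad a_{\mathfrak e}=-h\overline{s^2q_1q_2}\ne0,\quad b_{\mathfrak e}=d\bar s.$$
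The factors $e(-\beta h/q_1q_2)$ and $e_s(\cdot)$ do not depend on $t$, so we absorb them into $\phi_{\mathfrak e}$.

Write $q=q_2$ and $W_\nu(\mathbf x)=W(\mathbf x)e(\nu x_1x_2)$. Apply Poisson summation modulo $cqB$ to both variables in $u=n_1n_2$:
$$V_1=\frac U{(cqB)^2}\sum_{m_1,m_2\in\mathbb Z}\widehat{W_{\beta U/q}}\Big(\frac{m_1A_1}{cqB},\frac{m_2A_2}{cqB}\Big)\mathcal G_c\,\mathcal G_q\,\mathcal G_B.$$
The moduli $c,q,B$ are pairwise coprime, and the three complete sums are
$$
\begin{aligned}
\mathcal G_c&=\sum_{n_1,n_2\bmod c}e_c\big(\alpha\bar qn_1n_2+\overline{qB}(m_1n_1+m_2n_2)\big)=c\,e_c(-\bar\alpha\, m_1m_2\overline{qB^2}),\\
\mathcal G_q&=\sum_{n_1n_2\equiv h\overline{q_1}\ (q)}e_q\big(\overline{cB}(m_1n_1+m_2n_2)\big)=\mathrm{Kl}(m_1,\mu m_2;q),\\
\mathcal G_B&=\sum_{n_1,n_2\bmod B}\omega(n_1,n_2)\,e_B\big(\overline{cq}(m_1n_1+m_2n_2)\big).
\end{aligned}
$$
Here and below,
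$$\mu\equiv h\,\overline{q_1c^2B^2},\qquad\xi\equiv d\,\overline{cB^2}\pmod q.\tag{3.5}$$
For $m=m_1m_2$, additive reciprocity gives
$$e_c(-(d+st)m\overline{qB^2})=e_p(-tm\overline{qB^2})\,e_q(\xi m)\,e_{B^2}(dm\overline{cq})\,e\Big(-\frac{dm}{cqB^2}\Big).$$

Split the edges into $\lesssim1$ classes by fixing $q_1,q_2,s,d$ modulo $B^2$. Within a class, $\omega^*(m_1,m_2)=B^{-2}\mathcal G_B\,e_{B^2}(dm\overline{cq})$ is a fixed $1$-bounded function of period $B^2$.

Put $M_i=pSLB/A_i$. Since $SL=(X/p)^{1/2}$, we have $M_i\ge p^{1/2}/Z$. Hence
$$M_1M_2=pLB^2,\qquad M_1+M_2\lesssim p^{1/2}L.\tag{3.6}$$
The two smooth factors combine to give $W^{\mathbf z}(m_1/M_1,m_2/M_2)$, where
$$W^{\mathbf z}(\mathbf x)=\widehat{W_{z_1}}(z_2\mathbf x)\,e(-z_3x_1x_2),\qquad\mathbf z=\mathbf z(\mathfrak e)=\Big(\frac{\beta U}q,\frac{SL}{sq},\frac{dL}{sq}\Big).$$

We next remove the dependence of this weight on $\mathfrak e$. The point $\mathbf z(\mathfrak e)$ lies in the box $[-YZ^4,YZ^4]\times[\frac12,Z^4]\times[0,Z^4]$. Let $\sigma$ be a smooth cutoff with bounded derivatives, equal to $1$ on this box and supported within distance $1/4$ of it. Then
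$$W^{\mathbf z(\mathfrak e)}=\int_{\mathbf z\le\mathbf z(\mathfrak e)}\partial_{z_1}\partial_{z_2}\partial_{z_3}\big(\sigma(\mathbf z)W^{\mathbf z}\big)\,d\mathbf z,$$
where the inequality is coordinatewise. The integrand vanishes for $\mathbf z$ outside a set of volume $\lesssim1$. For each $\mathbf z$ it is a tame function $W^*$ of $\mathbf x$. If $W$ is null then every $W^{\mathbf z}$ is null, and hence so is $W^*$. We take the integral outside and absorb the condition $\mathbf z\le\mathbf z(\mathfrak e)$ into $\phi_{\mathfrak e}$.

Let $\mathcal V$ be the set of triples $v=(q,\mu,\xi)$, where $q\in(L/Z^4,L]$ is squarefree and coprime to $2hBp$, $\mu\in(\mathbb Z/q)^\times$ and $\xi\in\mathbb Z/q$. Define
$$F(v,t)=\sum_{m_1,m_2}W^*\Big(\frac{m_1}{M_1},\frac{m_2}{M_2}\Big)\omega^*(m_1,m_2)\,\mathrm{Kl}(m_1,\mu m_2;q)\,e_q(\xi m_1m_2)\,e_p(-tm_1m_2\overline{qB^2}).$$
We have replaced $V_1$ by $\frac{U}{cq^2}F(v_{\mathfrak e},t)$, where $v_{\mathfrak e}=(q_2,\mu,\xi)$ is given by (3.5). In the same way, $\overline{V_2}$ gives a function $G$ on a second copy $\mathcal W$ of $\mathcal V$, and a vertex $w_{\mathfrak e}$ with first coordinate $q_1$.

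Since $\frac pJ\big(\frac U{pSL^2}\big)^2=L^{-2}$, for some such $F,G,\phi$ we have
$$\mathcal T\lesssim L^{-2}\Big|\mathbb E_t\sum_{\mathfrak e}\phi_{\mathfrak e}\psi_{\mathfrak e}(t)F(v_{\mathfrak e},t)G(w_{\mathfrak e},t)\Big|.\tag{3.7}$$

### Step 5. Moments of $F$ and $G$

We claim that
$$\sum_v\mathbb E_t|F(v,t)|^4\lesssim p^2L^7,\qquad\sum_w\mathbb E_t|G(w,t)|^2\lesssim pL^5.\tag{3.8}$$
We prove both bounds for $F$. The proof of the second does not use that $W^*$ is null, so it applies to $G$.

By (B) and (3.6), the terms with $m_1m_2=0$ contribute $\lesssim q+M_1+M_2\lesssim p^{1/2}L$ to $F$. This is acceptable in both bounds, since $|\mathcal V|\le L^3$.

By (B), the other terms sum to $\sum_{fr=q}F_f$, where
$$F_f=f\sum_{m}\lambda_f^*(m)\,\mathrm{Kl}(1,\mu m;r)\,e_r(\xi fm)\,e_p(-tf^2m\overline{qB^2}).$$
Here $\lambda^*_f(0)=0$, and for $m\neq0$,
$$\lambda_f^*(m)=\sum_{m_1m_2=m}W^*\Big(\frac{fm_1}{M_1},\frac{fm_2}{M_2}\Big)\omega^*(fm_1,fm_2).$$
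With negligible error we may truncate $\lambda_f^*$ to $|m|\lesssim pL/f^2$. Thus $\|\lambda_f^*\|_2^2\lesssim pL/f^2$. If $W^*$ is null, Lemma 3 gives
$$\|\widehat{\lambda_f^*}\|_\infty\lesssim1+(M_1+M_2)/f\lesssim p^{1/2}L/f,\tag{3.9}$$
because the omitted terms with $m_1m_2=0$ satisfy the same bound trivially.

Let $\rho_f$ be the autocorrelation of $\lambda_f^*$, and put
$$N_{f,r}(t)=\sum_{n\bmod r}\Big|\sum_{m\equiv n\ (r)}\lambda_f^*(m)e_p(tm)\Big|^2=\sum_j\rho_f(jr)e_p(tjr).$$
Only $|j|\lesssim pL/(f^2r)\lesssim p$ occur, and $p\nmid r$. By orthogonality in $t$,
$$\mathbb E_tN_{f,r}\lesssim pL/f^2,\qquad\mathbb E_tN_{f,r}^2\lesssim\sum_j|\rho_f(jr)|^2.$$

As $(\mu,\xi)$ varies modulo $q$, the pair $(\mu,\xi f)$ takes each value modulo $r$ at most $f^2$ times. Put $t'=-tf^2\overline{qB^2}$, which runs over $\mathbb F_p$ with $t$. Lemma 2, followed by Cauchy–Schwarz, gives
$$\sum_{\mu,\xi}|F_f|^4\lesssim f^6r^4N_{f,r}(t')^2\le f^2L^4N_{f,r}(t')^2,\qquad\sum_{\mu,\xi}|F_f|^2\lesssim fL^3N_{f,r}(t').$$

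By the divisor bound, the second moment in (3.8) is therefore
$$\lesssim\sum_{fr\le L}\frac{pL^4}f\ll pL^5.$$
By (3.3) and (3.9), the fourth moment is
$$\lesssim\sum_ff^2L^4\Big(L\,\frac{p^2L^2}{f^4}+\frac{pL}{f^2}\cdot\frac{pL^2}{f^2}\Big)\ll p^2L^7.$$
This proves (3.8).

### Step 6. Degrees, and end of the proof

Fix a vertex $(q_2,\mu,\xi)$ and a label $b$. An edge at this vertex with this label satisfies
$$d\equiv\xi pB^2s\pmod{q_2},\qquad d\equiv bs\pmod p.$$
For two such pairs $(s,d)$ and $(s',d')$, it follows that $pq_2\mid ds'-d's$. So the reduced fractions $d/s\in(0,1)$ are spaced at least $pq_2/(4S^2)$ apart. By (3.1), there are $\lesssim S^2/(pL)$ of them.

Given $s$, the residue $\mu$ determines $q_1$ modulo $q_2$, which leaves $\lesssim1$ choices for $q_1$. The same argument applies to $\mathcal W$. Hence Lemma 1 applies with
$$\Gamma\lesssim S^2/L=J/(pL),\qquad|\mathcal V|\le L^3\le p^{2k-1}.$$

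By (3.8) and Cauchy–Schwarz, $\sum_v(\mathbb E_t|F|^4)^{1/2}\lesssim pL^5$. So (3.7) gives
$$\mathcal T\lesssim L^{-2}\cdot\frac J{pL}\cdot p^{-1/(8k)}\cdot pL^5=Xp^{-1/(8k)}.$$
Therefore (3.4) is
$$\ll Z^{C_0}X\big(Y^{-1/4}+Y^{C_0}p^{-1/(8k)}\big)$$
for an absolute constant $C_0\ge1$. Take $Y=X^{\varepsilon/(16kC_0)}$, and then take $\delta$ sufficiently small. This proves Proposition 5. $\square$

## 4. A linear equation on average

Fix a smooth real function $w$ supported in $[1/4,8]$ with $\int w=0$. Comparison with the integral shows that
$$\text{the sum of $w$ over any two-sided arithmetic progression in $\mathbb R$ is }O(1).\tag{4.1}$$
Given $H\ge1$, integers $b\ne0$ and $B\ge1$, and residues $r_0,v_0$ modulo $B$, put
$$\Delta(k,c)=\sum_{\substack{r,v\in\mathbb Z,\ \ kr-cv=b\\(r,v)\equiv(r_0,v_0)\ (B)}}w\Big(\frac{Hv}k\Big).$$
Also fix a smooth function $\Phi$ with $1_{[1,2]}\le\Phi\le1_{[1/2,3]}$.

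**Proposition 6.** *For every $\varepsilon>0$ there is $\eta>0$ with the following property. Suppose that*
$$1\le H\le L\le K^{1/2-\varepsilon},\qquad C,\,NL\in[K^{1-\eta},K],\qquad T:=L/H\le K^\eta,\qquad B,|b|\le K^\eta.$$
*Then for $|\gamma_\ell|\le1$,*
$$\mathcal M(C,N):=\sum_{c,n}\Phi\Big(\frac cC\Big)\Phi\Big(\frac nN\Big)\Big|\sum_{\ell\sim L}\gamma_\ell\Delta(\ell n,c)\Big|^2\ll K^{o(1)}b^2\,CNT.$$

*Proof.* Put $(C_j,N_j)=(2^jC,2^{-j}N)$. Let $j_0\ll\log K$ be the least $j\ge0$ with $C_j\ge K^{2\eta}L^2N_j$. For $0\le j\le j_0$ we have
$$K^{-\eta}\le C_j/N_j\le4K^{2\eta}L^2.\tag{4.2}$$
We bound $\mathcal M(C_{j_0},N_{j_0})$ directly, and then use Proposition 5 to compare consecutive values of $j$.

*The case $j=j_0$.* We have
$$\Delta(k,c)=\sum_{v\equiv v_0\ (B)}w(Hv/k)\,1_{cv\equiv kr_0-b\ (Bk)},$$
which has period $Bk$ in $c$. The congruence forces $(v,k)\mid b$. So for each $v$ it holds for a proportion at most $|b|/k$ of all $c$. Hence
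$$\mathbb E_c|\Delta(k,c)|\ll|b|/H.\tag{4.3}$$

For $f\mid k$, counting the solutions $i\bmod f$ of a linear congruence gives
$$\mathbb E_{i\bmod f}\,\Delta\Big(k,c+\frac{iBk}f\Big)=\sum_{g\mid(b,f)}\frac gf\sum_{\substack{v\equiv v_0\ (B),\ (v,f)=g\\cv\equiv kr_0-b\ (gBk/f)}}w\Big(\frac{Hv}k\Big)\ll\frac{|b|\tau(f)^2}f.\tag{4.4}$$
For the last bound, detect $(v,f)=g$ by Möbius inversion and apply (4.1).

Now consider the mean over $c$ of $\Delta(\ell n,c)\Delta(\ell'n,c)$. Shifts of $c$ by multiples of $B\ell'n$ fix the second factor. Averaging the first factor over these shifts gives (4.4) with $f=\ell/(\ell,\ell')$. With (4.3), the mean is therefore
$$\ll K^{o(1)}b^2\,\frac{(\ell,\ell')}{LH}.$$
The period is at most $B\ell\ell'n\ll K^{-\eta}C_{j_0}$. So by Poisson summation, the sum over $c$ with weight $\Phi(c/C_{j_0})$ is $C_{j_0}\widehat\Phi(0)$ times the mean, plus a negligible error. Summing over $\ell,\ell'$ and $n$ gives
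$$\mathcal M(C_{j_0},N_{j_0})\ll K^{o(1)}b^2CNT.\tag{4.5}$$

*Comparison of consecutive scales.* Expanding the square in $\mathcal M(C_j,N_j)$ gives a weighted count of solutions of
$$\ell nr-cv=b=\ell'nr'-cv'.\tag{4.6}$$
Put $A_1=C_j/H$ and $A_2=N_jT$. Every solution counted has $r,r'\asymp A_1$ and $v,v'\asymp A_2$. With $h=\ell rv'-\ell'r'v$, equation (4.6) implies
$$hn=b(v'-v),\qquad hc=b(\ell'r'-\ell r).\tag{4.7}$$
In particular $h\ll|b|T$.

If $h=0$ then $v=v'$. The product $cv\ll CNT$ then determines the solution up to $K^{o(1)}$ choices. So these terms contribute $\ll K^{o(1)}CNT$, for every $j$. Let $\mathcal O_j$ denote the contribution of $h\ne0$.

Fix $h\ne0$. Solutions of (4.6) correspond bijectively to solutions of $\ell rv'-\ell'r'v=h$ for which (4.7) defines integers $c,n$. For given $\ell,\ell'$, this integrality condition and the congruences modulo $B$ depend only on $r,v',r',v$ modulo $B|h|$. We split these four variables into residue classes modulo $B|h|$.

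Let tildes denote the normalized variables $\tilde\ell=\ell/L$, $\tilde r=r/A_1$, $\tilde v=v/A_2$, and likewise with primes. Then
$$\frac c{C_j}=\frac{bT}h(\tilde\ell'\tilde r'-\tilde\ell\tilde r),\qquad\frac n{N_j}=\frac{bT}h(\tilde v'-\tilde v),\qquad\frac{Hv}{\ell n}=\frac{\tilde v}{\tilde\ell\cdot(n/N_j)},$$
and similarly for $Hv'/(\ell'n)$. So the weight is a smooth function of $(\tilde r,\tilde v',\tilde r',\tilde v)$ that does not depend on $j$. Its derivatives of order $i$ are $\ll_i(|b|T)^i$.

Insert fixed smooth cutoffs restricting these four variables to be $\asymp1$, and expand the weight in a Fourier series on a fixed box. The coefficients are $O(1)$, and frequencies beyond $K^{3\eta}$ are negligible. Up to a negligible error, $\mathcal O_j$ is thus a sum of $K^{O(\eta)}$ expressions
$$\sum_{\ell,\ell'\sim L}\kappa(\ell,\ell')\sum_{\ell u-\ell'u'=h}\lambda_j(u)\lambda'_j(u'),\qquad\lambda_j(u)=\sum_{rv'=u}W\Big(\frac r{A_1},\frac{v'}{A_2}\Big)\omega(r,v'),$$
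with $\lambda'_j$ defined similarly in terms of $r',v$. Here $\kappa\ll1$. The data $\kappa$, $h$, and the functions $W,\omega$ of both sequences do not depend on $j$.

Passing from $j$ to $j+1$ doubles $A_1$ and halves $A_2$. By (2.1), the sequences $\lambda_j-\lambda_{j+1}$ and $\lambda'_j-\lambda'_{j+1}$ have null weights. We apply Proposition 5 to both terms on the right of
$$\lambda_j\otimes\lambda'_j-\lambda_{j+1}\otimes\lambda'_{j+1}=(\lambda_j-\lambda_{j+1})\otimes\lambda'_j+\lambda_{j+1}\otimes(\lambda'_j-\lambda'_{j+1}),$$
with $2L$ in place of $L$, with $\varepsilon/3$ in place of $\varepsilon$, and with $X=2LA_1A_2=2CNT^2$.

Its hypotheses hold when $\eta$ is small. Indeed $K\le X\le K^3$, and
$$(2L)^3/X\le4L^4K^{2\eta-2}\le X^{-\varepsilon}.$$
By (4.2), $A_1,A_2\ll K^\eta X^{1/2}$. The shift $h$, the periods and the Fourier frequencies are all $O(K^{3\eta})$.

We conclude that $\mathcal O_j-\mathcal O_{j+1}\ll K^{O(\eta)}X^{1-\delta}$, where $\delta$ depends only on $\varepsilon$. This is $\ll CN$ for small $\eta$. Summing over $j<j_0$ and using (4.5) completes the proof. $\square$

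**Corollary 7.** *For every $\varepsilon>0$ there is $\delta>0$ with the following property. Let $1\le H\le K^{1/2-\varepsilon}$ and $B,|b|,y\le K^\delta$. Let $g$ be completely multiplicative, $1$-bounded and supported on $y$-smooth numbers. For each $c$, let $\mathcal P_c$ be the intersection of a subinterval of $[1,K]$ with a residue class modulo $B$. Then*
$$\sum_{c\le K}\Big|\sum_{k\in\mathcal P_c}g(k)\Delta(k,c)\Big|\ll K^{2-\delta}/H.$$

*Proof.* Let $\eta\le\varepsilon/2$ be admissible in Proposition 6 for $\varepsilon/2$. Put $T_0=K^{\eta/2}$ and $\delta=\eta/20$.

The terms with $\min(c,k)\le K/T_0$ have $1\le cv\le8K^2/(HT_0)$ and $k\mid cv+b$. By the divisor bound they contribute $\ll K^{2+o(1)}/(HT_0)$. This includes the $O(K^{1+o(1)})$ terms with $cv+b=0$.

In the other terms, factor $k=\ell n$ by (E) with $L_0=HT_0$. Fix $P^-(\ell)$ and $\ell\bmod B$, and split into dyadic ranges $c\sim C$, $n\sim N$, $\ell\sim L$. Then $T_0\le T=L/H\le yT_0$, and the hypotheses of Proposition 6 hold.

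For given $c,n$, the only remaining condition linking $\ell$ to them is that $\ell$ lies in an interval. We remove it by Fourier expansion, at a cost $O(\log K)$. By Cauchy–Schwarz and Proposition 6, the total is
$$\ll K^{o(1)}yB|b|\max CNT^{1/2}\ll K^{2+o(1)}\frac{yB|b|}{HT_0^{1/2}}\ll\frac{K^{2-\delta}}H.\qquad\square$$

## 5. Proofs of the theorems

### Proof of Theorem 2

We may assume $a_2>0$, and we write $a=a_1$. It suffices to treat $q\sim Q$ with $Q\le x^{2/3-\varepsilon}$. All sums over $q$ below are restricted to $q\sim Q$ and $(q,a)=1$. Put
$$K=D\max(Q,x^{1/3}),\qquad M_0=x/K\in[x^{1/3},x^{2/3}].$$

The terms with $n\le M_0$ contribute $\ll x^{o(1)}(Q+M_0D^2)$, which is acceptable. For $n>M_0$, write $n=m'k$ by (E), with $M_0<m'\le yM_0$. Then $k\le K$. Fix $z=P^-(m')\le y$, remove the condition $m'k\le x$ by (C), and put $m=a_2m'$. The sum is then $\ll x^{o(1)}y\sup\Sigma$, where
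$$\Sigma=\sum_q\sum_{m\sim M}|E_q(m)|,\qquad E_q(m)=\sum_{k\le K}g(k)\mathcal E_D(mk\bar a;q).$$
The supremum is over $M_0\le M\le ya_2M_0$ and over the functions $g(k)=f(k)k^{it}1_{P^+(k)\le z}$. These are completely multiplicative.

Fix a smooth $w_0$ with $1_{[1/2,2]}\le w_0\le1_{[1/4,4]}$, and put
$$\mathcal D(H)=H\sum_q\sum_mw_0\Big(\frac{Hm}q\Big)|E_q(m)|^2.$$
By Cauchy–Schwarz, $\Sigma^2\ll M^2\mathcal D(Q/M)$. We will prove that
$$\mathcal D(Q/M)\ll x^{o(1)}K^2/D.\tag{5.1}$$
This bounds the total by $x^{1+o(1)}y^2a_2D^{-1/2}\le x^{1-\eta/5+o(1)}$, which suffices.

**The range $H\le2$.** Put $G(\chi)=\sum_{k\le K}g(k)\chi(k)$. Each class modulo $q$ contains $O(1/H)$ of the relevant $m$. So
$$\mathcal D(H)\ll\sum_q\frac1{\varphi(q)}\sum_{\substack{\chi\bmod q\\ \operatorname{cond}\chi>D}}|G(\chi)|^2\ll x^{o(1)}K\Big(\frac KD+Q\Big)\ll x^{o(1)}\frac{K^2}D.\tag{5.2}$$
For the middle bound, fix $d=q/\operatorname{cond}\chi$ and apply the large sieve to $g(k)1_{(k,d)=1}$ in each dyadic range of conductors. This proves (5.1) when $Q/M\le2$.

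**The range $H>2$.** Suppose now that $Q/M>2$. Then $Q>x^{1/3}$ and $K=DQ$. Since $x\ge Q^{3/2+2\varepsilon}$, for small $\eta$ we have
$$Q/M\le DQ^2/x\le K^{1/2-\varepsilon}.$$
Put $w(z)=w_0(z)-\frac12w_0(z/2)$. This function is supported in $[1/4,8]$, has integral zero, and satisfies
$$\mathcal D(H)-\mathcal D(H/2)=H\sum_q\sum_mw\Big(\frac{Hm}q\Big)|E_q(m)|^2.$$
By telescoping and (5.2), it suffices to show, for $1\le H\le K^{1/2-\varepsilon}$, that
$$\sum_q\sum_mw\Big(\frac{Hm}q\Big)|E_q(m)|^2\ll x^{o(1)}\frac{K^2}{DH}.\tag{5.3}$$

Write $E_q=P_q-R_q$, where
$$P_q(m)=\sum_{\substack{k\le K\\mk\equiv a\ (q)}}g(k),\qquad R_q(m)=\frac1{\varphi(q)}\sum_{\substack{\chi\bmod q\\ \operatorname{cond}\chi\le D}}\chi(m\bar a)G(\chi).$$

We make two preliminary observations. First, $Q/H$ is much larger than $|a|$. So the divisor bound gives
$$\#\{(q,m,k):\ m\asymp Q/H,\ k\le K,\ q\mid mk-a\}\ll x^{o(1)}\frac{KQ}H=x^{o(1)}\frac{K^2}{DH}.\tag{5.4}$$
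Second, if $mk-a=qv$, then $|Hm/q-Hv/k|\le H|a|/q\le K^{-1/3}$. In the terms involving $P_q$ we may therefore replace $w(Hm/q)$ by $w(Hv/k)$. By (5.4), the total error is $\ll D^{O(1)}K^{5/3}/H$, which is acceptable.

Below, $\delta$ is the exponent of Corollary 7, and $\eta$ is small in terms of $\delta$.

*The term $|R_q|^2$.* Let $\chi,\chi'$ modulo $q$ have conductors at most $D$. Detect $(m,q)=1$ by Möbius inversion, and split $m$ into classes modulo the conductor of $\chi\overline{\chi'}$. By (4.1),
$$\sum_mw(Hm/q)\chi\overline{\chi'}(m)\ll D^2\tau(q).$$
So this term contributes $\ll D^{O(1)}K^2/Q=D^{O(1)}K$, which is acceptable.

*The cross terms.* If $mk\equiv a\pmod q$, then $\overline{\chi(m\bar a)}=\chi^*(k)$, where $\chi^*$ is the primitive character inducing $\chi$. So these terms contribute
$$\ll x^{o(1)}D\sum_{\substack{\chi^*\text{ primitive}\\ \operatorname{cond}\chi^*\le D}}\ \sum_q\Big|\sum_{k\le K}g(k)\chi^*(k)\sum_{\substack{m,v\\km-qv=a}}w\Big(\frac{Hv}k\Big)\Big|.$$
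By Corollary 7 with $c=q$, $b=a$ and $B=1$, this is $\ll D^{O(1)}K^{2-\delta}/H$.

*The term $|P_q|^2$.* Here we sum $g(k)\overline{g(c)}$ over $k,c\le K$ with
$$mk-a=qv,\qquad mc-a=qr.\tag{5.5}$$
The terms with $k=c$ are acceptable by (5.4). Otherwise, since $(m,q)=1$, we have $k-c=qt$ with $0<|t|\le D$. Then
$$kr-cv=-at,\qquad k\equiv c,\quad v\equiv r\pmod t.\tag{5.6}$$
Conversely, a solution of (5.6) gives a solution of (5.5), with $q=(k-c)/t$ and $m=(v-r)/t$.

For fixed $t$ and $c$, the condition $q\sim Q$ restricts $k$ to an interval. The condition $(q,a)=1$ depends only on $k$ modulo $B=|at|\le D^2$. Split $k,r,v$ into classes modulo $B$ and apply Corollary 7 with $b=-at$. These terms contribute $\ll D^{O(1)}K^{2-\delta}/H$.

For small $\eta$, these bounds give (5.3). This proves Theorem 2. $\square$

### Proof of Theorem 1

Take $\eta\le\eta_1$ admissible in Theorem 2, and let $f$ be the indicator function of the $y$-smooth numbers. For $(q,a_1a_2)=1$,
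$$\Psi(x,y;a_1\overline{a_2},q)-\frac{\Psi_q(x,y)}{\varphi(q)}=\sum_{n\le x}f(n)\mathcal E_D(n\overline{a_1}a_2;q)+\frac1{\varphi(q)}\sum_{\substack{\chi\bmod q\\1<\operatorname{cond}\chi\le D}}\chi(\overline{a_1}a_2)\sum_{n\le x}f(n)\chi(n).$$
Take $C\ge30/\eta$ and $\delta\le\eta/10$, both admissible in (D). After summing absolute values over $q$, the second term is bounded by (D). By Theorem 2, the first contributes $\ll x^{1-\eta/10}$.

We have the standard estimate $\Psi(x,y)\ge\Psi(x,(\log x)^C)=x^{1-1/C+o(1)}$, and $y\le x^{1/C}$. Hence $x^{1-\eta/10}\ll\Psi(x,y)/y$, and (1.2) follows. Enlarging $C$ so that $C\delta\ge A$ gives (1.1) with $\alpha=2/3$. $\square$
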